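\documentclass[oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{Lines and Rank Bounds for Depth-Four Identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a simple and minimal vanishing sum of $k$ terms, each a product of $s$ polynomials of degree at most $\delta$. We show that over any field, the factors have transcendence degree $O(k^4\delta^{10}\log^2(ks\delta))$. This proves the rank conjecture of Beecken, Mittmann, and Saxena in positive characteristic. We obtain the bound by constructing a large family of lines along which every factor is constant. These lines are found by restricting the identity to planes and degenerating the resulting plane curves.
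\end{abstract}
\maketitle

\section{Introduction}
Over a field $\KK$, a \emph{depth-four identity} with parameters $(k,s,\delta)$ is an equation
\begin{equation}\label{eqn:identity}
T_1+\ldots+T_k=0,\qquad T_i=\prod_{j=1}^s f_{ij},
\end{equation}
in which the $f_{ij}\in\KK[x_1,\ldots,x_n]$ are non-zero polynomials of degree at most $\delta$. A basic question in polynomial identity testing is how many independent quantities such an equation can involve. One must exclude common factors and vanishing subsums, since either allows unrelated polynomials to be introduced at will.

\begin{defn}[Rank]
The identity \eqref{eqn:identity} is \emph{simple} if $\gcd(T_1,\ldots,T_k)=1$. It is \emph{minimal} if $\sum_{i\in I}T_i\neq 0$ for every non-empty proper subset $I$ of $[k]=\{1,\ldots,k\}$. Its \emph{rank} is the transcendence degree over $\KK$ of the field generated by the $f_{ij}$.
\end{defn}

\noindent The rank is trivially at most $ks$. M.~Beecken, J.~Mittmann, and N.~Saxena, who introduced this notion, predicted that it is far smaller:

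\begin{conj}[Rank Conjecture {\cite[Conjecture 28]{BMS}}]\label{conj:rank}
The rank of a simple and minimal identity \eqref{eqn:identity} is bounded by
\begin{enumerate}
\item a polynomial in $\delta$ and $k$, if $\KK$ has characteristic zero;\label{part:zero}
\item a polynomial in $\delta$, $k$, and $\log s$, if $\KK$ has positive characteristic.\label{part:pos}
\end{enumerate}
\end{conj}

The case $\delta=1$ is well understood. Following work of Dvir and Shpilka \cite{DS} and Kayal and Saraf \cite{KSaraf}, Saxena and Seshadhri obtained the bounds $O(k^2)$ over $\mathbb{R}$ and $O(k^2\log s)$ over any field \cite{SS11,SS13}. For $\delta\geq 2$, progress has come through the non-linear Sylvester--Gallai theorems proposed by Gupta \cite{Gupta}. In characteristic zero, these give bounds independent of $s$ when $k=3$ and $\delta=2$ \cite{PS}, when $k=3$ \cite{GOS}, and when $\delta=2$ \cite{GOSSS}. There are also identity tests which bypass rank bounds \cite{DDS,GW}. In positive characteristic, we know of no published rank bound sublinear in $s$, even for $k=3$ and $\delta=2$.

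Our main result settles part (\ref{part:pos}) of Conjecture \ref{conj:rank} for all values of the parameters.

\begin{thm}\label{thm:rank}
Over any field, a simple and minimal identity \eqref{eqn:identity} has rank at most
\[
R=300\,k^4\delta^{10}\log_2^2(4ks\delta).
\]
\end{thm}

\noindent The theorem is also valid in characteristic zero, but there it falls short of part (\ref{part:zero}) of the conjecture because of its dependence on $s$.

The next example, of a type found in \cite{KSaxena,SS11}, shows that some dependence on $s$ is unavoidable in positive characteristic. It also displays the mechanism of our proof.

\begin{ex}[Additive polynomials]\label{ex:additive}
Let $\KK$ have characteristic $p$, and let $V$ be the $\FF_p$-span of variables $z_1,\ldots,z_m$. The polynomial $\prod_{\ell\in V}(y+\ell)$ is additive in $y$, so
\[
\prod_{\ell\in V}(y+\ell)+\prod_{\ell\in V}(y'+\ell)-\prod_{\ell\in V}(y+y'+\ell)=0.
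\]
This identity is simple and minimal, with $s=p^m$ and rank $2+\log_p s$.

On a general plane, the factors define $3s$ lines. The first term vanishes along the line $y=0$, and this forces the lines of the other two terms to meet there in pairs. Now move the plane until $y$ becomes constant on it. The line $y=0$ goes to infinity, and each pair becomes parallel. Doing the same with the lines $y+z_1=0$, $y+z_2=0$, and so on multiplies the size of these parallel classes by $p$ each time. Each step imposes only two conditions on the plane, and there is room for only $O(\log s)$ steps.
\end{ex}

For a general identity, the factors define plane curves, and parallelism must be replaced by contact at infinity. Carrying this out leads to the following statement.

\begin{thm}\label{thm:ratios}
Let $\KK$ be algebraically closed. Given an identity \eqref{eqn:identity}, let $x\in\KK^n$ be a point at which no non-empty proper subsum of the $T_i$ vanishes. Then the cone
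\[
L_x=\left\{w\in\KK^n\ \middle|\ \frac{T_i(x+tw)}{T_j(x+tw)}\ \textrm{is independent of $t$ for all $i,j$}\right\}
\]
has codimension at most $e=150\,k^4\delta^7\log_2^2(4ks\delta)$.
\end{thm}

We then pass from the ratios of the terms to the individual factors. This gives a geometric strengthening of Theorem \ref{thm:rank}:

\begin{thm}\label{thm:lines}
Let $\KK$ be algebraically closed, and let \eqref{eqn:identity} be simple and minimal. For every $x\in\KK^n$, the cone
\[
\cN_x=\left\{w\in\KK^n\ \middle|\ f_{ij}(x+tw)\ \textrm{is independent of $t$ for all $i,j$}\right\}
\]
has codimension at most $R$.
\end{thm}

Two ingredients of our argument come from the case $\delta=1$. The first is to eliminate terms by successively setting factors equal to zero, as in \cite{DS,KSaxena,SS13}. The second is the doubling argument of Saxena and Seshadhri \cite{SS11}, which limits the number of independent matchings among linear forms. A potential function recording how polynomials factor under successive restrictions is used in \cite{GOS}. Our potential is different: it is built from infinitely near points of plane curves. Since a plane curve of degree $\delta$ has only $O(\delta^2)$ coefficients, all our estimates remain polynomial in $\delta$. No derivatives are used, so the characteristic plays no role.

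We introduce this potential in \S\ref{sec:curves} and determine its behaviour under degeneration. In \S\ref{sec:planes} we apply it to families of planes to obtain Theorem \ref{thm:ratios}. Theorems \ref{thm:lines} and \ref{thm:rank} are deduced in \S\ref{sec:rank}.

Extending the ground field affects neither rank, simplicity, nor minimality, so we take $\KK$ to be algebraically closed from now on. The theorems are trivial if $k=2$, so we assume $k\geq 3$ and $s,\delta\geq 1$. Throughout, we write
\[
D=ks\delta,\qquad \Lambda=\log_2(4D),\qquad \rho=\delta^2+1.
\]

\section{Degenerations of Plane Curves}\label{sec:curves}
\subsection{Preliminaries}
Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $\KK$. For a finite tuple $a$ of elements of $\Omega$, the \emph{locus} of $a$ is the irreducible $\KK$-variety with generic point $a$. We write $\dim a=\trdeg_\KK \KK(a)$ for its dimension. The $\Omega$-points of the locus are the \emph{specializations} of $a$.

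By a \emph{place} we mean a valuation ring $\cO$ of $\Omega$ containing $\KK$, together with a $\KK$-algebra homomorphism $\cO\to\Omega$, $c\mapsto \bar c$, whose kernel is the maximal ideal. Every $\KK$-algebra homomorphism from a subalgebra of $\Omega$ to $\Omega$ extends to a place \cite[Lemma 5.19 and Theorem 5.21]{AM}. In particular, every specialization is induced by a place. We will often use the following case of Gauss's lemma: if a polynomial over $\cO$ has a unit as its constant term, then each of its factors over $\Omega$ with constant term $1$ has coefficients in $\cO$.

\begin{defn}[Curves]
A \emph{curve} is an irreducible polynomial $q\in\Omega[X,Y]$ of degree at most $\delta$, such that $q(0,0)=1$ and $q\notin\Omega[X]$. We identify $q$ with its tuple of coefficients, so that
\[
\dim q\leq \delta(\delta+3)/2\leq 2\delta^2.
\]
Given a place, a curve $q\in\cO[X,Y]$ is \emph{rigid} if $\dim \bar q=\dim q$.
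\end{defn}

\noindent For a curve $q$ and any $\lambda\in\Omega$, the polynomial $q(\lambda,Y)$ is non-zero, since $X-\lambda$ does not divide $q$.

\begin{lemma}\label{lemma:rigid}
Fix a place and a curve $q\in\cO[X,Y]$.
\begin{enumerate}
\item If $q$ is rigid, then the algebraic closure $\KK_q$ of $\KK(q)$ is contained in $\cO$, and the place restricts to an embedding of $\KK_q$ in $\Omega$. In particular, $\bar q$ is a curve of the same degree as $q$.\label{part:rigid}
\item If $q$ is not rigid, then every curve $q'$ dividing $\bar q$ satisfies $\dim q'\leq \dim q-1$.\label{part:nonrigid}
\end{enumerate}
\end{lemma}
\begin{proof}
If $q$ is rigid, then $\KK[q]\to\KK[\bar q]$ is a surjection of affine domains of equal dimension, hence an isomorphism. Every non-zero element of $\KK[q]$ is thus a unit of $\cO$. This gives $\KK(q)\subset\cO$, and $\KK_q\subset\cO$ follows since $\cO$ is integrally closed. For the second claim, the coefficients of $q'$ are algebraic over $\KK(\bar q)$, and $\dim \bar q<\dim q$.
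\end{proof}

\subsection{Contact at infinity}
The points of \emph{level one} are the points of the line at infinity in $\PP^2(\Omega)$. A point of level $l+1$ is a point on the exceptional curve obtained by blowing up a point of level $l$.

We label these points in the usual way. A point of level one is given by $c\in\PP^1(\Omega)$, and has local coordinates $(1/X,\,Y/X-c)$ if $c\neq\infty$ and $(1/Y,\,X/Y)$ if $c=\infty$. Above a point with local coordinates $(a,b)$, the points of the next level are again given by $c\in\PP^1(\Omega)$, with local coordinates $(a,\,b/a-c)$ or $(b,\,a/b)$, respectively. This identifies the set of points of level $l$ with $\PP^1(\Omega)^l$.

For such a point $\tau$, let $m_\tau(q)$ be the multiplicity at $\tau$ of the strict transform of the projective closure of $V(q)$. Intersecting with the line at infinity and with the exceptional curves shows that for every $l$,
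\begin{equation}\label{eqn:level}
1\leq \sum_{\tau\ \textrm{of level}\ l} m_\tau(q)\leq \deg q.
\end{equation}
For distinct curves $q$ and $q'$, B\'ezout's theorem and Noether's formula for intersection multiplicities \cite[Example 12.4.2]{Fulton} give
\begin{equation}\label{eqn:noether}
\dim_\Omega \Omega[X,Y]/(q,q')+\sum_\tau m_\tau(q)\,m_\tau(q')=\deg q\cdot\deg q'.
\end{equation}
Here the sum runs over the points of all levels. If a point lies on both curves, then so do its predecessors, so its level is at most $\delta^2$.

\begin{defn}[Marks]
A \emph{mark} of a curve $q$ is a point $\tau$ of level at most $\rho=\delta^2+1$ with $m_\tau(q)>0$.
\end{defn}

By \eqref{eqn:level}, a curve $q$ has at most $\rho\deg q$ marks. A place induces a map $\PP^1(\Omega)\to\PP^1(\Omega)$ which sends everything outside $\cO$ to $\infty$. Applying it to each entry gives a map $\tau\mapsto\bar\tau$ on points of each level. The marks of $q$ have entries in $\PP^1(\KK_q)$, and their construction commutes with embeddings of fields. Lemma \ref{lemma:rigid}(\ref{part:rigid}) therefore shows that if $q$ is rigid, then $\tau\mapsto\bar\tau$ is a bijection from the marks of $q$ to those of $\bar q$, and it preserves multiplicities.

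\begin{lemma}\label{lemma:merge}
Fix a place, and let $q$ and $q'$ be distinct rigid curves with a common zero in $\Omega^2\setminus\cO^2$. Then there are marks $\tau$ of $q$ and $\tau'$ of $q'$ such that $\tau\neq\tau'$ and $\bar\tau=\bar\tau'$.
\end{lemma}
\begin{proof}
Suppose first that $\bar q=\bar q'$. Let $\tau$ be a mark of $q$ of level $\rho$; it is not a mark of $q'$. On the other hand, $\bar\tau$ is a mark of $\bar q'$, so it equals $\bar\tau'$ for some mark $\tau'$ of $q'$.

Now suppose that $\bar q\neq\bar q'$. We claim that
\begin{equation}\label{eqn:drop}
\dim_\Omega\Omega[X,Y]/(\bar q,\bar q')<\dim_\Omega\Omega[X,Y]/(q,q').
\end{equation}
To prove this, we may make a linear change of coordinates over $\KK$ after which the coefficient of $Y^{\deg q}$ in $q$ is a unit of $\cO$. Then $\cO[X,Y]/(q)$ is a free $\cO[X]$-module of finite rank. Let $r\in\cO[X]$ be the determinant of multiplication by $q'$ on this module. The two sides of \eqref{eqn:drop} are $\deg\bar r$ and $\deg r$. Let $(\xi,\eta)$ be the given common zero. If $\xi$ were in $\cO$, then $\eta$ would be integral over $\cO$, hence in $\cO$. So $\xi$ is a root of $r$ outside $\cO$, and the leading coefficient of $r$ cannot be a unit. This proves \eqref{eqn:drop}.

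The degrees of $q$ and $q'$ are preserved by the place, so the sum in \eqref{eqn:noether} is strictly larger for $(\bar q,\bar q')$ than for $(q,q')$. If the lemma were false, every common mark of $\bar q$ and $\bar q'$ would come from a common mark of $q$ and $q'$ with the same multiplicities. The sum could then not increase.
\end{proof}

\subsection{The potential of a configuration}
A \emph{configuration} is a finite set $S$ of curves whose degrees add up to at most $D$. Given a place, a configuration $S'$ is a \emph{degeneration} of $S$ if $S\subset\cO[X,Y]$ and every curve of $S'$ divides $\bar q$ for some $q\in S$.

The function $h(c)=c\log_2(4D/c)$ is increasing and concave on $[0,D]$, with $h(0)=0$ and $h(1)=\Lambda$. For a multiset $S$ of at most $D$ curves, let $c_S(\tau)$ be the number of members having $\tau$ as a mark, and set
\[
E(S)=\sum_\tau h(c_S(\tau))=\sum_{q\in S}\ \sum_{\tau\ \textrm{mark of}\ q}\log_2\frac{4D}{c_S(\tau)}.
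\]
Removing a curve does not increase $E$, and adding a curve $q$ increases $E$ by at most $\rho\Lambda\deg q$. We define the \emph{potential} of a configuration to be
\[
\Phi(S)=E(S)+2\rho\Lambda\sum_{q\in S}\deg q\cdot\dim q.
\]
Using $\rho\leq 2\delta^2$, we find that for $S\neq\emptyset$,
\begin{equation}\label{eqn:phibound}
1\leq\Phi(S)\leq (2\delta^3+8\delta^5)\Lambda\,|S|\leq 10\,\delta^5\Lambda\,|S|.
\end{equation}

\begin{defn}[Tied curves]
Let $S$ be a configuration and $\lambda\in\Omega$. A curve $q\in S$ is \emph{tied in $S$ along $X=\lambda$} if either $q(\lambda,Y)$ has no root, or it has a root in common with $q'(\lambda,Y)$ for some $q'\in S\setminus\{q\}$.
\end{defn}

\begin{prop}\label{prop:potential}
Fix a place, and let $S'$ be a degeneration of $S$.
\begin{enumerate}
\item We have $\Phi(S')\leq\Phi(S)$.\label{part:monotone}
\item If $\lambda\in\Omega\setminus\cO$ and $b$ curves are tied in $S$ along $X=\lambda$, then\label{part:strict}
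\[
\Phi(S')\leq\Phi(S)-\frac{b}{4\delta}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $S_0$ be the set of rigid curves of $S$, and let $S_1$ be the multiset of their images $\bar q$. Set
\[
\nu=\sum_{q\in S\setminus S_0}\deg q.
\]
Choose a maximal collection of disjoint pairs in $S_0$ such that the two curves of each pair have a common zero outside $\cO^2$. Let $\mu\geq 0$ be the number of pairs. We first show that
\begin{equation}\label{eqn:munu}
\Phi(S')\leq\Phi(S)-\mu-\nu,
\end{equation}
which implies (\ref{part:monotone}).

We have
\[
E(S_0)-E(S_1)=\sum_{q\in S_0}\ \sum_{\tau\ \textrm{mark of}\ q}\log_2\frac{c_{S_1}(\bar\tau)}{c_{S_0}(\tau)},
\]
and every summand is non-negative. For each chosen pair $\{q,q'\}$, take $\tau$ and $\tau'$ as in Lemma \ref{lemma:merge}. No rigid curve has both of them as marks, so
\[
c_{S_1}(\bar\tau)\geq c_{S_0}(\tau)+c_{S_0}(\tau').
\]
Hence one of the summands indexed by $(q,\tau)$ and $(q',\tau')$ is at least $1$. As the pairs are disjoint, $E(S_1)\leq E(S_0)-\mu\leq E(S)-\mu$.

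We obtain $S'$ from $S_1$ by first removing some curves, and then adding some factors of the $\bar q$ with $q\in S\setminus S_0$. Therefore
\[
E(S')\leq E(S)-\mu+\rho\Lambda\nu.
\]
By Lemma \ref{lemma:rigid}, we also have
\[
\sum_{q\in S'}\deg q\cdot\dim q\leq\sum_{q\in S}\deg q\cdot\dim q-\nu.
\]
Together these give $\Phi(S')\leq\Phi(S)-\mu-\rho\Lambda\nu$, and \eqref{eqn:munu} follows.

For (\ref{part:strict}), let $U\subset S$ consist of the curves which are not rigid or which belong to a chosen pair, so that $|U|\leq\nu+2\mu$. No point of the line $X=\lambda$ is in $\cO^2$. By maximality, each point of this line therefore lies on at most one curve of $S\setminus U$.

Consider a tied curve $q\notin U$. If $q(\lambda,Y)$ had no root, then $\lambda$ would be a root of the leading coefficient of $q$ with respect to $Y$. This would give $\lambda\in\KK_q\subset\cO$, which is false. So $q$ shares a point of the line with another curve of $S$, necessarily one in $U$. The curves of $U$ meet the line in at most $\delta|U|$ points, and hence
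\[
b\leq(\delta+1)|U|\leq 4\delta(\mu+\nu).
\]
Combining this with \eqref{eqn:munu} completes the proof.
\end{proof}

\section{Families of Planes}\label{sec:planes}
\subsection{Restricting the identity}
Our aim in this section is Theorem \ref{thm:ratios}. After a translation, we may assume that $x=0$. Thus
\begin{equation}\label{eqn:nosubsum}
\sum_{i\in I}T_i(0)\neq 0\qquad\textrm{for all}\ \emptyset\neq I\subsetneq[k].
\end{equation}
We view a pair $\pi=(v,w)\in\Omega^n\times\Omega^n$ as a parametrized plane, allowing $v$ and $w$ to be dependent. Set
\[
T_i^\pi(X,Y)=T_i(Xv+Yw).
\]
This polynomial has constant term $T_i(0)\in\KK^*$, and its irreducible factors have degree at most $\delta$. For $\emptyset\neq I\subset[k]$, let $S_I(\pi)$ be the set of curves whose multiplicity as a factor of $T_i^\pi$ is not the same for all $i\in I$. This is a configuration. We abbreviate $S_{\{i,j\}}$ to $S_{ij}$. For any fixed $i\in I$, we have
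\begin{equation}\label{eqn:union}
S_I(\pi)=\bigcup_{j\in I}S_{ij}(\pi).
\end{equation}
The set $S_{ij}(\pi)$ is empty exactly when $T_i^\pi/T_j^\pi\in\Omega(X)$. Setting $Y=0$, we see that this is equivalent to
\begin{equation}\label{eqn:ratio}
T_i^\pi(X,Y)\,T_j(Xv)=T_j^\pi(X,Y)\,T_i(Xv).
\end{equation}

\begin{lemma}\label{lemma:degeneration}
For any place with $\pi\in\cO^{2n}$, the configuration $S_I(\bar\pi)$ is a degeneration of $S_I(\pi)$.
\end{lemma}
\begin{proof}
Write $T_i^\pi=T_i(0)\prod_q q^{a_i(q)}$, where the $q$ are distinct irreducible polynomials with constant term $1$. By Gauss's lemma they lie in $\cO[X,Y]$, and $T_i^{\bar\pi}=T_i(0)\prod_q\bar q^{\,a_i(q)}$. Any $q'\in S_I(\bar\pi)$ must then divide $\bar q$ for some $q$ whose exponents $a_i(q)$, $i\in I$, are not all equal. Since $q'$ involves $Y$, so does $q$. Thus $q\in S_I(\pi)$.
\end{proof}

Set $\psi(S)=1+\ln\Phi(S)$ for a non-empty configuration $S$, and $\psi(\emptyset)=0$. If $S'$ is a degeneration of $S$, then $\psi(S')\leq\psi(S)$ by Proposition \ref{prop:potential}(\ref{part:monotone}). More precisely, for $S\neq\emptyset$ we have
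\begin{equation}\label{eqn:logdrop}
\psi(S)-\psi(S')\geq\frac{\Phi(S)-\Phi(S')}{\Phi(S)},
\end{equation}
including the case $S'=\emptyset$. We define
\[
\Psi(\pi)=\sum_{J\subset[k],\ 2\leq|J|\leq 3}\psi(S_J(\pi)).
\]
By Lemma \ref{lemma:degeneration}, no summand of $\Psi$ increases under specialization of $\pi$. Since $D\geq 3\delta$ and $\Lambda\leq 2D$, the bound \eqref{eqn:phibound} gives $\psi(S)\leq 7\ln D\leq 5\Lambda$. There are $\binom{k+1}{3}\leq k^3/6$ summands, so
\begin{equation}\label{eqn:psibound}
0\leq\Psi(\pi)\leq\tfrac{5}{6}k^3\Lambda.
\end{equation}

Let $G$ be the connected group of transformations
\[
(v,w)\mapsto(\alpha v+\beta w,\ \gamma w),\qquad \alpha\gamma\neq 0.
\]
Such a transformation replaces $T_i^\pi(X,Y)$ by $T_i^\pi(\alpha X,\beta X+\gamma Y)$.

\begin{defn}[Families]
A \emph{family} is an irreducible closed $\KK$-subvariety $P\subset\Aff^n\times\Aff^n$ which is stable under $G$. We set $\Psi(P)=\Psi(\pi)$ for a generic point $\pi$ of $P$, and call $P$ \emph{final} if $S_{[k]}(\pi)=\emptyset$.
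\end{defn}

\noindent Any two generic points are specializations of each other, so the choice of $\pi$ is irrelevant. Every family contains $(0,0)$. By \eqref{eqn:nosubsum}, a generic point $(v,w)$ of a family thus satisfies
\begin{equation}\label{eqn:generic}
\sum_{i\in I}T_i(v)\neq 0\qquad\textrm{for all}\ \emptyset\neq I\subsetneq[k].
\end{equation}

\subsection{Splitting along a line}
We next specialize the plane so that more and more terms vanish on the line $X=1$. When this can no longer be done, all the curves which distinguish the remaining terms are tied.

\begin{lemma}\label{lemma:line}
Let $P$ be a family which is not final, with generic point $\pi_0$. Then there are $\pi_1\in P(\Omega)$ and $I\subset[k]$ such that
\begin{enumerate}
\item $\dim\pi_1\geq\dim P-2k\delta$;\label{part:dim}
\item every curve of $S_I(\pi_1)$ is tied in $S_I(\pi_1)$ along $X=1$;\label{part:tied}
\item $S_I(\pi_0)\neq\emptyset$.\label{part:nonempty}
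\end{enumerate}
\end{lemma}
\begin{proof}
Given $\pi\in P(\Omega)$ and $\emptyset\neq I\subset[k]$, write
\[
U_i=T_i^\pi/\gcd(T_j^\pi\mid j\in I)\qquad\textrm{for}\ i\in I,
\]
where the greatest common divisor is taken to have constant term $1$. The curves dividing some $U_i$ are exactly those of $S_I(\pi)$. We call $(\pi,I)$ \emph{admissible} if the following hold:
\begin{itemize}
\item[(a)] The polynomials $U_i(1,Y)$, $i\in I$, are all non-zero, and their sum is zero.
\item[(b)] For all $i,j\in[k]$ with $S_{ij}(\pi_0)=\emptyset$, we have $T_i^\pi/T_j^\pi=T_i^{\pi_0}/T_j^{\pi_0}$.
\end{itemize}
By \eqref{eqn:identity} and \eqref{eqn:generic}, the pair $(\pi_0,[k])$ is admissible.

Suppose that $(\pi,I)$ is admissible and that some $q\in S_I(\pi)$ is not tied in $S_I(\pi)$ along $X=1$. We will construct an admissible pair $(\bar\pi,I')$ with $I'\subsetneq I$ and $\dim\bar\pi\geq\dim\pi-\delta-1$.

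Choose a root $\eta$ of $q(1,Y)$. No other curve of $S_I(\pi)$ vanishes at $(1,\eta)$. By (a), neither does any factor of a $U_i$ which lies in $\Omega[X]$. Hence $U_i(1,\eta)\neq 0$ for every $i$ in
\[
I'=\{i\in I\mid q\ \textrm{does not divide}\ U_i\},
\]
which is a non-empty proper subset of $I$.

Let $F$ be the algebraic closure of $\KK(\pi)$ in $\Omega$. It contains $\eta$ and the coefficients of $q$. Choose $\gamma$ transcendental over $F$, and replace $\pi=(v,w)$ by $(v+\eta w,\gamma w)\in P(\Omega)$. This substitutes $\eta X+\gamma Y$ for $Y$ in all our polynomials, and preserves admissibility. It lowers $\dim\pi$ by at most one, since the old point and $\gamma$ are recovered from the new point by adjoining $\eta$ and $\gamma$. We keep the names $\pi$, $v$, $w$, $q$, and $U_i$ for the new objects. We now have
\[
q(1,Y)=c_1Y+\ldots+c_\delta Y^\delta,\qquad U_i(1,0)\neq 0\quad\textrm{for}\ i\in I',
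\]
with $c_1,\ldots,c_\delta\in\gamma F[\gamma]$.

Let $\KK'\subset F$ be the algebraic closure of $\KK(v)$, and let $A\subset F[\gamma]$ be the $\KK'$-algebra generated by the coordinates of $w$ and the coefficients of $q$. Setting $\gamma=0$ shows that $(c_1,\ldots,c_\delta)$ is a proper ideal of $A$. Let $\mathfrak p$ be a minimal prime over it. By Krull's height theorem, $\dim A/\mathfrak p\geq\dim A-\delta$. Embed $A/\mathfrak p$ in $\Omega$ over $\KK'$, and extend the resulting map $A\to\Omega$ to a place. This place fixes $\KK'$ and sends $\pi$ to a point $\bar\pi=(v,\bar w)$ of $P(\Omega)$. Since $\bar q$ divides some $T_i^{\bar\pi}$, its coefficients are algebraic over $\KK'(\bar w)$. Consequently
\[
\trdeg_{\KK'}\KK'(\bar w)=\dim A/\mathfrak p\geq\trdeg_{\KK'}\KK'(w)-\delta,
\]
that is, $\dim\bar\pi\geq\dim\pi-\delta$. In total, we have lost at most $\delta+1$ dimensions.

We check that $(\bar\pi,I')$ is admissible. The $U_i$ and their normalized factors have coefficients in $\cO$ by Gauss's lemma. Since $\bar q(1,Y)=0$, we have $\bar U_i(1,Y)=0$ for $i\in I\setminus I'$, and so
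\[
\sum_{i\in I'}\bar U_i(1,Y)=0.
\]
The polynomial $U_i(X,0)$ divides $T_i(Xv)\in\KK'[X]$ and has constant term in $\KK^*$, so its coefficients lie in $\KK'$. Thus $\bar U_i(1,0)=U_i(1,0)\neq 0$ for $i\in I'$. The polynomials attached to $(\bar\pi,I')$ are the $\bar U_i$, $i\in I'$, divided by their greatest common divisor, which does not vanish at $(1,0)$. This gives (a). For (b), the ratio in question is determined by \eqref{eqn:ratio}, and the place preserves this equation and fixes $v$.

Starting from $(\pi_0,[k])$, we repeat this construction as long as possible. It ends after fewer than $k$ steps, at an admissible pair $(\pi_1,I)$ satisfying (\ref{part:dim}) and (\ref{part:tied}). Suppose that $S_I(\pi_0)=\emptyset$. Then $I\neq[k]$, since $P$ is not final. Write $\pi_0=(v_0,w_0)$ and fix $j\in I$. By (b) and \eqref{eqn:ratio}, the polynomials attached to $(\pi_1,I)$ satisfy
\[
T_j(Xv_0)\sum_{i\in I}U_i=U_j\sum_{i\in I}T_i(Xv_0).
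\]
Setting $X=1$ and using (a), we obtain $\sum_{i\in I}T_i(v_0)=0$. This contradicts \eqref{eqn:generic}, so (\ref{part:nonempty}) holds.
\end{proof}

\subsection{Moving the line to infinity}

\begin{prop}\label{prop:step}
Every family $P$ which is not final contains a family $P'$ with
\[
\dim P'\geq\dim P-2k\delta,\qquad \Psi(P')\leq\Psi(P)-\frac{1}{80\,\delta^6\Lambda}.
\]
\end{prop}
\begin{proof}
Take $\pi_0$, $\pi_1=(v,w)$, and $I$ as in Lemma \ref{lemma:line}. Choose $\alpha,\beta,\gamma$ algebraically independent over $\KK(\pi_1)$, and set
\[
\pi_2=(\alpha v+\beta w,\ \gamma w)\in P(\Omega).
\]
The curves of $S_I(\pi_2)$ are the $q(\alpha X,\beta X+\gamma Y)$ for $q\in S_I(\pi_1)$. Each of them is therefore tied in $S_I(\pi_2)$ along $X=1/\alpha$.

Let $Z\subset\Aff^1\times P$ be the locus of $(\alpha,\pi_2)$. If $G$ acts on $\Aff^1$ through the scaling factor of $v$, then $Z$ is the closure of the union of the $G$-translates of the locus of $(1,\pi_1)$. In particular, $Z$ is stable under $G$, and $\dim Z\geq\dim\pi_1+1$. The intersection $Z\cap(\{0\}\times P)$ is non-empty, as we see by specializing $\alpha$ to $0$. Let $\{0\}\times P'$ be one of its irreducible components. Then
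\[
\dim P'=\dim Z-1\geq\dim P-2k\delta.
\]
Since $G$ is connected, $P'$ is a family. Let $\pi_3$ be a generic point of $P'$, and choose a place sending $(\alpha,\pi_2)$ to $(0,\pi_3)$. For this place, $1/\alpha\notin\cO$.

No summand of $\Psi$ increases as we pass from $\pi_0$ to $\pi_2$ and on to $\pi_3$. Suppose first that $S_I(\pi_2)=\emptyset$. By \eqref{eqn:union} and Lemma \ref{lemma:line}(\ref{part:nonempty}), there are $i,j\in I$ with $S_{ij}(\pi_0)\neq\emptyset$ and $S_{ij}(\pi_2)=\emptyset$. The corresponding summand drops by at least $1$, which suffices.

Suppose instead that $S_I(\pi_2)\neq\emptyset$. Choose $i,j\in I$ for which $N=|S_{ij}(\pi_2)|$ is maximal, so that $N>0$. Consider the distinct sets $J=\{i,j,l\}$ with $l\in I$, including $J=\{i,j\}$. By \eqref{eqn:union}, each satisfies $0<|S_J(\pi_2)|\leq 2N$. Let $b_J$ be the number of curves tied in $S_J(\pi_2)$ along $X=1/\alpha$. Every curve of $S_{ij}(\pi_2)$ either misses this line, or meets it in a point of another curve lying in some $S_{il}(\pi_2)$. It is thus counted by at least one $b_J$, and $\sum_J b_J\geq N$. Proposition \ref{prop:potential}(\ref{part:strict}), together with \eqref{eqn:phibound} and \eqref{eqn:logdrop}, now yields
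\[
\Psi(\pi_2)-\Psi(\pi_3)\geq\sum_J\frac{b_J/(4\delta)}{10\,\delta^5\Lambda\cdot 2N}\geq\frac{1}{80\,\delta^6\Lambda}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratios}]
Begin with the family $\Aff^n\times\Aff^n$ and apply Proposition \ref{prop:step} repeatedly. By \eqref{eqn:psibound}, we reach a final family $P$ after at most $75\,k^3\delta^6\Lambda^2$ steps. Its codimension is at most $150\,k^4\delta^7\Lambda^2=e$.

Let $(v,w)$ be a generic point of $P$. Equation \eqref{eqn:ratio} holds for all $i$ and $j$, and setting $X=0$ gives
\[
T_i(Yw)\,T_j(0)=T_j(Yw)\,T_i(0).
\]
These are the equations defining $L_0$. Hence $L_0$ contains the locus of $w$, whose dimension is at least $\dim P-n\geq n-e$.
\end{proof}

\section{Rank of Identities}\label{sec:rank}
\subsection{Bounding the rank}
The factors need not be constant along the lines provided by Theorem \ref{thm:ratios}. For the identity $x_1+x_2-(x_1+x_2)=0$, for instance, the cone $L_x$ contains $w=x$. However, such a line can only meet the zero set of a factor in a point where a second factor vanishes. We will show that this cannot happen on many parallel lines in a common plane.

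\begin{proof}[Proof of Theorem \ref{thm:lines}]
Choose $x,u\in\Omega^n$ whose $2n$ coordinates are algebraically independent over $\KK$. By minimality, no non-empty proper subsum of the $T_i$ vanishes at $x$. We apply Theorem \ref{thm:ratios} over the algebraic closure of $\KK(x)$, and let $w_0$ be a generic point, over that field, of a component of $L_x$ of maximal dimension. Let $\cL\subset\Aff^n\times\Aff^n$ be the locus of $(x,w_0)$ over $\KK$. It is irreducible of dimension at least $2n-e$. It is stable under scaling of the second factor, and so contains $\Aff^n\times\{0\}$. Consequently, for every $y\in\Omega^n$ the fiber $\cL_y$ is a non-empty cone of dimension at least $n-e$.

Let $f$ be an irreducible factor of some $T_i$. By simplicity, there is a term $T_j$ which is not divisible by $f$. The polynomials $T_i(x+tw_0)$ and $T_j(x+tw_0)$ are proportional. Each root of $f(x+tw_0)$ is therefore a root of $f'(x+tw_0)$ for some irreducible factor $f'$ of $T_j$. Choose one such $f'$ for each root, and let $g\in\KK[x_1,\ldots,x_n]$ be their product. Then $g$ is coprime to $f$, it has degree at most $\delta^2$, and
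\[
f(x+tw_0)\ \textrm{divides}\ g(x+tw_0)^\delta\quad\textrm{in}\ \Omega[t].
\]
Consider any $(y,w)\in\cL(\Omega)$ with $f(y)\neq 0$, and a place sending $(x,w_0)$ to $(y,w)$. The constant term of $f(x+tw_0)$ is a unit of $\cO$, so by Gauss's lemma the above quotient lies in $\cO[t]$. We conclude that
\begin{equation}\label{eqn:divides}
f(y+tw)\ \textrm{divides}\ g(y+tw)^\delta.
\end{equation}

Now set $M=\delta^3+\delta$, choose distinct $a_1,\ldots,a_M\in\KK$, and let
\[
C=\bigcap_{m=1}^M\cL_{x+a_mu}.
\]
This cone does not depend on $f$. All components of all the $\cL_{x+a_mu}$ pass through the origin, so
\[
\dim C\geq n-Me\geq n-R.
\]

Fix $w\in C$. The homogenizations of $f$ and $g$ are coprime, so their common zero set has codimension at least two in $\PP^n$. It thus misses the closure of the generic line $a\mapsto x+au$. Pull these two forms back along $(z,a,t)\mapsto(z,\,zx+au+tw)$. The resulting ternary forms have no common zero on the line $t=0$, and hence no common factor. By B\'ezout's theorem, the polynomials
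\[
f(x+au+tw)\quad\textrm{and}\quad g(x+au+tw)
\]
have at most $\delta^3$ common zeros $(a,t)$.

Since $f(x+a_mu)\neq 0$, it follows from \eqref{eqn:divides} that every root of $f(x+a_mu+tw)$ gives such a common zero. So for at least $M-\delta^3=\delta$ values of $m$, the polynomial $f(x+a_mu+tw)$ has no root, and is independent of $t$. For $l\geq 1$, the coefficient of $t^l$ in $f(x+au+tw)$ is a polynomial in $a$ of degree at most $\delta-1$. It has $\delta$ roots, so it vanishes. In particular, $f(x+tw)=f(x)$. This holds for every irreducible factor $f$, and thus $C\subset\cN_x$.

This proves the theorem for the generic point $x$. The cones $\cN_y$ are the fibers of a closed subset of $\Aff^n\times\Aff^n$ defined over $\KK$, which must then have a component of dimension at least $2n-R$ dominating the first factor. As with $\cL$, this component contains $\Aff^n\times\{0\}$, so each of its fibers has dimension at least $n-R$.
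\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
The rank $r$ is the dimension of the image of the map $\Aff^n\to\Aff^{ks}$ given by the $f_{ij}$. The fiber of this map through a general point $x$ has dimension $n-r$, and it contains $x+\cN_x$. By Theorem \ref{thm:lines}, $r\leq R$.
\end{proof}

\subsection{Consequences and examples}

\begin{ex}[Dependence on $\delta$]
Consider the identity
\[
y_1\cdots y_\delta+z_1\cdots z_\delta-(y_1\cdots y_\delta+z_1\cdots z_\delta)=0,
\]
where the first two terms are products of $\delta$ variables and the last has a single non-constant factor. It is simple and minimal, with $k=3$, $s=\delta$, and rank $2\delta$. A polynomial dependence on $\delta$ in Theorem \ref{thm:rank} is therefore necessary. More generally, in fixed positive characteristic there are simple and minimal identities whose rank is at least a constant multiple of $\delta k\log s$ \cite{BMS}. The bound of Theorem \ref{thm:rank} is polynomial in this lower bound. We do not expect its exponents to be optimal.
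\end{ex}

\begin{rem}
Beecken, Mittmann, and Saxena show that a strict upper bound $r$ for the rank gives a deterministic black-box identity test for expressions $\sum_{i=1}^k\prod_{j=1}^sf_{ij}$, provided that the characteristic is zero or exceeds $\delta^r$ \cite{BMS}. Its running time is $(\delta rsn)^{O(rk\delta^2)}$. By Theorem \ref{thm:rank} we may take $r=\lfloor R\rfloor+1$. In these characteristics, their test thus runs in quasi-polynomial time whenever $k$ and $\delta$ are polylogarithmic in $sn$.
\end{rem}

\end{document}
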